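\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
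\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mal}{Mal}
\DeclareMathOperator{\Sym}{Sym}

\title{Malgrange-Galois groupoid of isomonodromy equations with parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Malgrange-Galois groupoid of the sixth Painlev\'e equation is known for fixed parameters and for the whole four-parameter family. We compute it for the isomonodromy equations of logarithmic $\mathrm{SL}_r$-connections with $n$ poles on curves of genus $g$, for all $r\geq2$ and all $(g,n)\neq(1,1)$ with $3g-3+n>0$. The exponents are treated as variables and may range over any irreducible algebraic subvariety. The groupoid consists of all transformations that preserve the exponents, the equations and the symplectic form. The only exception is Painlev\'e VI with parameters fixed at a Picard value. In particular this settles the case of Garnier and Schlesinger systems. It follows that a solution depending analytically on the exponents satisfies no additional partial differential equation, unless it already satisfies an additional algebraic equation.
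\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Malgrange-Galois groupoid of the equations of isomonodromic deformation. The model is the Schlesinger system
\begin{equation}\label{eq:schl}
dA_i=-\sum_{j\neq i}[A_i,A_j]\,\frac{d(t_i-t_j)}{t_i-t_j},\qquad 1\leq i,j\leq n-1,
\end{equation}
for traceless $r\times r$ matrices, taken up to simultaneous conjugation. The eigenvalues of $A_1,\dots,A_{n-1}$ and of $A_n=-\sum_{i<n}A_i$ are first integrals, called the \emph{exponents}. For $r=2$ one obtains the Garnier systems, and for $r=2$, $n=4$ the sixth Painlev\'e equation.

We treat the exponents as variables $s$ in an irreducible algebraic variety $S$. It may be the whole space of exponents, a single point, or any subvariety in between. For curves of genus $g$ with $n$ marked points, the equations become a foliation $\cF$ on a moduli space of connections $M\to T\times S$, where $T$ is the space of times. The fibers of $M\to T\times S$ carry a symplectic form $\omega$. Throughout the paper,
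\begin{equation}\label{eq:range}
r\geq2,\qquad 3g-3+n>0,\qquad (g,n)\neq(1,1).
\end{equation}
When $(g,n,r)=(0,4,2)$ the exponents are $\pm\theta_i/2$. They form a \emph{Picard point} if $\theta\in(\frac12+\Z)^4$, or if $\theta\in\Z^4$ has odd sum. In all other cases there is no Picard point. Our main result says that $s$ and $\omega$ are the only transverse invariants of $\cF$.

\medskip
{\noindent\bf Theorem \ref{th:main}. }{\it Unless $S$ is a Picard point, the Malgrange-Galois groupoid of the isomonodromy foliation is
$$
\Mal(\cF)=\Big\{\phi\colon(M_t,m)\to(M_{t'},m')\ \Big|\ s\circ\phi=s;\ \ \phi^*\omega=\omega\Big\}.
$$}

The exception is necessary: at a Picard point the groupoid also preserves a transverse affine structure \cite{CasalePicard,CL}. The theorem gives the following hypertranscendence statement.

\medskip
{\noindent\bf Corollary \ref{co:pde}. }{\it Let $\dim S>0$ and let $\sigma(t,s)$ be a solution depending analytically on $s\in S$. If the graph of $\sigma$ is Zariski dense in $M$, then every algebraic partial differential equation in $(t,s)$ satisfied by $\sigma$ is a consequence of the isomonodromy equations.}
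\medskip

We recall what was known. Nonlinear differential Galois theory in its present form is due to Umemura \cite{Umemura} and Malgrange \cite{Malgrange}. Casale \cite{CasaleP1} computed the groupoid of Painlev\'e I. Cantat and Loray \cite{CL} treated Painlev\'e VI for fixed parameters, using the dynamics of the mapping class group on cubic surfaces; see also \cite{DDLT}. Casale and Davy \cite{CD} treated all Painlev\'e equations for very general parameters, and Nogueira and Reis \cite{NR} recently decided which Painlev\'e equations are transversally primitive. The closest result to ours, and the starting point of this work, concerns variable parameters.

\begin{theo}[Bl\'azquez-Sanz, Casale, D\'iaz Arboleda \cite{BCD}]
Let $\vec X$ be the Hamiltonian vector field of Painlev\'e VI on $\C^3\times\C^4$, with coordinates $(x,p,q)$ and parameters $s\in\C^4$. Then $\Mal(\vec X)$ consists of the transformations that preserve $s$, $dx$, $\vec X$, and the class of $dp\wedge dq$ modulo $dx$ and $ds$.
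\end{theo}

This is the case $(g,n,r)=(0,4,2)$, $S=\C^4$ of Theorem \ref{th:main}, and the theorem of Cantat and Loray is the case where $S$ is a point. Both concern phase spaces of dimension two. We know of no earlier computation for Garnier systems in several variables, in higher rank or in higher genus, nor for arbitrary subfamilies of Painlev\'e VI.

The proof in \cite{BCD} combines \cite{CL}, the Kiso--Morimoto theorem \cite{Kiso} and the classification of algebraic solutions of Painlev\'e VI. Our proof uses none of these and has three steps.
\begin{enumerate}
\item A differential invariant that is preserved by a Dehn twist is preserved by the corresponding twist flows, and also by the flow of a quadratic Hamiltonian.
\item Brackets with this quadratic Hamiltonian produce Hamiltonians whose leading terms are all the powers of certain covectors.
\item These covectors span the cotangent space, including the directions of the parameters.
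\end{enumerate}
The twist flows are those of Goldman \cite{Goldman}. Approximating them by powers of Dehn twists is the idea behind the ergodicity theorems of \cite{PX,GX}; step (1) applies it to jets. In step (3) we twist a curve repeatedly to separate matrix coefficients, as is done in \cite{BCL}. As in \cite{Kiso,BCD}, a Lie algebra of vector fields is controlled through its symbol.

We do not treat irregular singularities, the once-punctured torus, groups other than $\mathrm{SL}_r$, or the invariant subvarieties of $M$ on which a local monodromy is not regular.

\subsection{Organization of the paper}
Section \ref{s:setting} describes the foliation and its groupoid. Section \ref{s:twists} contains step (1) and the formalism of symbols. Steps (2) and (3) are carried out on the four-holed sphere in Section \ref{s:sphere}. The main theorem and its consequences are proved in Section \ref{s:main}. Appendices \ref{a:products} and \ref{a:adjugate} contain the required results on matrices and do not depend on the rest of the paper.

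\subsection{Notation and conventions}
We write $G=\mathrm{SL}_r(\C)$, $\TT$ for its diagonal torus, $\ft$ for the Lie algebra of $\TT$, and $\langle\,,\rangle$ for the trace form. For a matrix $a$ we put $\chi_k(a)=\tr\wedge^ka$ and $\chi=(\chi_1,\dots,\chi_r)$. On $G$ we regard $\chi$ as a map to $\C^{r-1}$. A matrix is \emph{regular} if it has a cyclic vector; $\chi$ is a submersion at such matrices. Each fiber of $\chi$ is irreducible of dimension $r^2-r$ and is a finite union of conjugacy classes, of which the regular one is dense. The bundle of $k$-frames of a manifold $Y$ is $\mathrm R_kY$. A vector field \emph{annihilates} a function on $\mathrm R_kY$ if its prolongation does. \emph{General} means outside a proper algebraic, or analytic, subset.

\section{Isomonodromy foliations}\label{s:setting}

\subsection{Character varieties}
Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, and $\Gamma$ its pure mapping class group. A \emph{curve} in $\Sigma$ is a simple closed curve that bounds neither a disc nor a once-punctured disc.

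Let $\cX=\cX(\Sigma)$ be the variety of conjugacy classes of irreducible representations $\rho\colon\pi_1(\Sigma)\to G$ whose monodromy at each puncture is regular. The values of $\chi$ at the punctures define a map $\partial\colon\cX\to\cA=(\C^{r-1})^n$. We use the following standard facts \cite{Goldman,GHJW}.

The variety $\cX$ is smooth, with tangent spaces $H^1(\Sigma,\ad\rho)$, and $\partial$ is a submersion. Its fibers $\cX_c$ carry the $\Gamma$-invariant Goldman symplectic form. Let $\gamma$ be a curve. Near a point where $\rho(\gamma)$ has distinct eigenvalues, choose a holomorphic branch $\ell=(\ell_1,\dots,\ell_r)\in\ft$ of their logarithms, and a basis in which $\rho(\gamma)=e^\ell$. Cutting along $\gamma$ and regluing by $t\in\TT$ gives the \emph{twist} $t\cdot\rho$. With suitable normalizations:
\begin{itemize}
\item[(T1)] for $\theta\in\ft$, the Hamiltonian flow of $\langle\theta,\ell\rangle$ at time $z$ is $\rho\mapsto e^{z\theta}\cdot\rho$;
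\item[(T2)] the Dehn twist along $\gamma$ is $\rho\mapsto e^{\ell(\rho)}\cdot\rho$.
\end{itemize}

For $(g,n,r)=(0,4,2)$, a point $c$ is given by four traces $\tau_i=2\cos\pi\theta_i$. We call $c$ and $\cX_c$ \emph{Picard} if all $\tau_i$ vanish, or if all are $\pm2$ with product $-16$. This agrees with the definition in the introduction.

\subsection{Moduli of connections}
Let $T$ be a smooth irreducible variety carrying a family of $n$-pointed smooth projective curves of genus $g$. We assume that the image $\Gamma_T$ of $\pi_1(T)$ in $\Gamma$ has finite index. Examples are finite \'etale covers of the moduli stack, and the configuration space of the $t_i$ in \eqref{eq:schl}.

The space of exponents is $\Lambda=\{(\lambda_{ij})\in\C^{nr}:\sum_j\lambda_{ij}=0\text{ for all }i\}$. Taking $e^{-2\pi\sqrt{-1}\lambda_{ij}}$ as eigenvalues gives a map $\Lambda\to\cA$ with discrete fibers. Let $S\subset\Lambda$ be an irreducible subvariety. Our statements are birational, so we replace $S$ by its smooth locus. We put
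$$\cY=S\times_\cA\cX.$$
This is a complex Poisson manifold, whose symplectic leaves are the fibers of $\cY\to S$. The group $\Gamma$ acts on it over $S$.

Let $M\to T\times S$ be the moduli space of stable parabolic connections of rank $r$ with trivial determinant and exponents in $S$. For $n=0$ we take irreducible connections. Let $s\colon M\to S$ be the projection and $M_t$ the fiber over $t\in T$. We need three known results.
\begin{itemize}
\item[(F1)] $M$ is smooth over $T\times S$. It carries an algebraic foliation $\cF$, complementary to the fibers $M_t$, along which $s$ is constant. For each $c$, the analogue of $\cX_c$ for $\mathrm{GL}_r$ is irreducible.
\item[(F2)] Let $\widetilde T$ be the universal cover of $T$. Monodromy identifies a dense open subset of $M\times_T\widetilde T$ biholomorphically with $\widetilde T\times\cY$. The leaves of $\cF$ become the sets $\widetilde T\times\{y\}$, and the deck group acts on $\cY$ through $\Gamma_T$.
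\item[(F3)] The Goldman form corresponds to an algebraic relative symplectic form $\omega$ on $M\to T\times S$.
\end{itemize}
For $n>0$ these are due to Inaba, for all exponents: see \cite[\S2]{Inaba} and the sections of that paper on irreducibility and on the symplectic structure. His numerical hypothesis holds under \eqref{eq:range}. For $n=0$ see \cite[\S\S7, 8, 11]{Simpson}. For (F3) see also \cite{Iwasaki,Boalch,Biswas}. These references mostly concern $\mathrm{GL}_r$. Tensoring with a holomorphic connection of rank one gives a finite \'etale map, which transfers the statements to trivial determinant. Only the irreducibility of $\cX_c$ does not transfer directly; it is proved in Lemma \ref{lm:general}.

\subsection{Malgrange-Galois groupoid}
We use the description of the groupoid by its invariants \cite[\S\S2--3]{BCD}, \cite{CD}, in transverse form. Let $\mathrm R_k(M/T)$ be the bundle of $k$-frames of the fibers $M_t$. These frames include the directions of $S$. Transport along the leaves prolongs $\cF$ to an algebraic foliation $\cF^{(k)}$ on $\mathrm R_k(M/T)$.

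\begin{definition}
A \emph{differential invariant} of $\cF$ is a rational first integral of some $\cF^{(k)}$. The \emph{Malgrange-Galois groupoid} $\Mal(\cF)$ is the groupoid of symmetries of these functions. In other words, it is the Zariski closure of the set of formal isomorphisms $(M_t,m)\to(M_{t'},m')$ that leave them unchanged.
\end{definition}

Let $\cG$ be the groupoid of formal isomorphisms between the fibers $M_t$ that preserve $s$ and $\omega$. It is defined by $s$, the components of the Poisson bivector in a frame, and their derivatives. By (F2) and (F3) these are differential invariants, so $\Mal(\cF)\subset\cG$. To prove equality we must show that every differential invariant is constant on the orbits of $\cG$.

\subsection{General representations}
Fix a pants decomposition $\cP$ of $\Sigma$ in which every curve lies between two distinct pairs of pants. It exists under \eqref{eq:range}: it corresponds to a connected trivalent graph with $n$ legs, first Betti number $g$, and no loop. For $\delta\in\cP$, let $\Sigma_\delta$ be the four-holed sphere formed by $\delta$ and the two adjacent open pairs of pants.

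\begin{lemma}\label{lm:general}
Let $c\in\cA$.
\begin{itemize}
\item[(a)] $\cX_c$ is non-empty and irreducible.
\item[(b)] The map $\rho\mapsto(\chi(\rho(\delta)))_{\delta\in\cP}$ is dominant on $\cX_c$. A general $\rho\in\cX_c$ is irreducible on each pair of pants, and all $\rho(\delta)$ have distinct eigenvalues.
\item[(c)] For such a $\rho$, the restriction to $\Sigma_\delta$ lies in $\cX(\Sigma_\delta)$. Every nearby point of $\cX(\Sigma_\delta)$ with the same boundary classes is the restriction of a point of $\cX_c$ close to $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Assign general conjugacy classes to the curves of $\cP$. Each pair of pants is bounded by at least one of these curves, and by none of them twice. By Lemma \ref{lm:products} it carries an irreducible representation with the prescribed boundary classes. Gluing gives a point of $\cX_c$. So (b) will follow from (a).

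Let $\overline\Sigma$ be the closed surface and $E=H^1(\overline\Sigma,\mu_r)$. The tensor product map from $\cX_c\times H^1(\overline\Sigma,\C^*)$ to the $\mathrm{GL}_r$ analogue of $\cX_c$ is a Galois covering with group $E$. By (F1), $E$ permutes the components of $\cX_c$ transitively. This proves (a) if $g=0$.

Let $g>0$ and let $\delta$ be a non-separating curve. After applying a mapping class to $\cP$ we may assume $\delta\in\cP$. By the construction above and the transitivity of $E$, each component contains a $\rho$ that is irreducible on all pairs of pants and such that $\rho(\delta)$ has distinct eigenvalues. The connected set $\TT\cdot\rho$ lies in this component. Twisting by a scalar $\zeta\in\mu_r$ is tensoring by the character $\zeta^{(\delta,\cdot)}$, where $(\,,)$ is the intersection form. So this character preserves every component. Such characters generate $E$, which proves (a).

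For (c), note that the boundary classes do not change. The gluing isomorphisms can therefore be deformed along with the representation of $\Sigma_\delta$.
\end{proof}

In particular $\cY$ is connected and $M$ is irreducible.

\begin{corollary}\label{co:general}
Let $\delta\in\cP$.
\begin{itemize}
\item[(a)] For every curve $\gamma$ of $\Sigma_\delta$, the map $\rho\mapsto\chi(\rho(\gamma))$ is dominant on every $\cX_c$.
\item[(b)] Assume that $S$ is not a Picard point. Let $Z\subset\cX(\Sigma_\delta)$ be Zariski closed, and suppose that it contains no non-Picard fiber of $\partial$. Then a general point of $\cY$ restricts to a point outside $Z$.
\end{itemize}
\end{corollary}

\begin{proof}
Statement (a) follows from Lemma \ref{lm:general}(c), and from Lemma \ref{lm:general}(b) applied to $\Sigma_\delta$ with the decomposition $\{\gamma\}$.

For (b), we claim that a general point of $\cY$ restricts to a non-Picard fiber. There are finitely many Picard fibers. If $\Sigma=\Sigma_\delta$, the claim holds because $S\to\cA$ has discrete fibers. Otherwise one boundary curve of $\Sigma_\delta$ belongs to $\cP$, and its trace is not constant. By Lemma \ref{lm:general}(c), the restrictions of nearby points fill an open subset of this non-Picard fiber. The fiber is irreducible, so this subset is not contained in $Z$.
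\end{proof}

\section{Dehn twists and differential invariants}\label{s:twists}

A \emph{differential function} of order $k$ on $\cY$ is a meromorphic function on $\mathrm R_k\cY$ which, over small charts of $\cY$, is a quotient of two polynomials in the derivatives of the frame, with holomorphic coefficients. In this section $I$ is a differential function of order $k$ that is invariant under a subgroup of finite index of $\Gamma$.

\subsection{From twists to flows}

\begin{proposition}\label{pr:flows}
Let $\gamma$ be a curve such that $\rho\mapsto\chi(\rho(\gamma))$ is dominant on the fibers of $\cY\to S$. For every local branch of $\ell$, the Hamiltonian vector fields of $\ell_1,\dots,\ell_r$ and of $\langle\ell,\ell\rangle$ annihilate $I$.
\end{proposition}

\begin{proof}
Let $K$ be the maximal compact subgroup of $\TT$. Call a point of $\cY$ \emph{good} if $\rho(\gamma)$ is conjugate to a topological generator of $K$. Fix a good point $y_0$, a branch $\ell$ near $y_0$, and a $k$-frame $\varphi$ at $y_0$. Put $\ell^0=\ell(y_0)$. For $t\in\TT$ near $1$ and $z\in\C$, consider the germ at $y_0$ of
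$$\Phi_{t,z}(y)=t\,e^{z(\ell(y)-\ell^0)}\cdot y .$$
Its $k$-jet is holomorphic in $t$ and polynomial in $z$. Write $I=P/Q$ over a chart around $y_0$. Then
$$E(t,z)=P(\Phi_{t,z}\circ\varphi)\,Q(\varphi)-P(\varphi)\,Q(\Phi_{t,z}\circ\varphi)$$
is a polynomial in $z$ whose coefficients are holomorphic in $t$.

Choose $N\geq1$ such that the $N$-th power of the Dehn twist preserves $I$. By (T2), the $m$-th power of the twist is $\Phi_{e^{m\ell^0},m}$. So $E(e^{m\ell^0},m)=0$ whenever $m\in N\Z$ and $e^{m\ell^0}$ is near $1$. Every $t\in K$ near $1$ is a limit of such points with $m\to\infty$. If $E$ were not zero, its leading coefficient in $z$ would thus vanish on an open subset of $K$, and hence identically. Therefore $E=0$.

Differentiate $E$ at $(t,z)=(1,0)$ and use (T1). We find that $Q\,\vec XP-P\,\vec XQ$ vanishes at $\varphi$ when $\vec X$ is the Hamiltonian field of $\ell_i$ or of $\langle\ell-\ell^0,\ell-\ell^0\rangle$. By linearity the same holds for $\langle\ell,\ell\rangle$.

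The branches of $\ell$ form a covering $\widetilde\cY$ of the connected open subset of $\cY$ where $\rho(\gamma)$ has distinct eigenvalues. The topological generators of $K$ are Zariski dense in $\TT$. By dominance, each component of $\widetilde\cY$ therefore contains a good point at which $\ell$ is a submersion. Near this point the good points are the preimage under $\ell$ of a dense subset of $\mathrm{Lie}(K)$. A holomorphic function vanishing on them is zero. The proposition follows by analytic continuation.
\end{proof}

\subsection{The symbol}
Let $p\in\cY$, let $\fm$ be the maximal ideal of germs at $p$, and let $V=\fm/\fm^2$ be the cotangent space. The Poisson bracket induces a skew form $B$ on $V$. Its kernel consists of the covectors coming from $S$.

Let $\cL_p$ be the space of germs of functions whose Hamiltonian vector field annihilates $I$. It contains the constants and is closed under the Poisson bracket. Its \emph{symbol} consists of the spaces
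$$\fg_m=(\cL_p\cap\fm^m)/(\cL_p\cap\fm^{m+1})\subset\Sym^mV,\qquad m\geq1.$$
We have $\{\fg_2,\fg_m\}\subset\fg_m$ for the constant Poisson bracket that $B$ defines on $\Sym V$.

\begin{definition}
A subspace $U\subset V$ is \emph{full} if $\Sym^mU\subset\fg_m$ for all $m\geq1$.
\end{definition}

The next lemma is a variant of the transvection argument of Picard--Lefschetz theory \cite[\S4.4]{Deligne}. It does not require $B$ to be non-degenerate.

\begin{lemma}\label{lm:sum}
If $U$ and $U'$ are full and $B(U,U')\neq0$, then $U+U'$ is full.
\end{lemma}

\begin{proof}
Take $u\in U$ and $u'\in U'$ with $B(u,u')\neq0$. The operator $\{u^2,\cdot\}$ is nilpotent on $\Sym^mV$ and preserves $\fg_m$. Hence $\fg_m$ contains
$$\exp\big(z\{u^2,\cdot\}\big)\,u'^m=\big(u'+2zB(u,u')u\big)^m$$
for all $z\in\C$. In particular $(u+u')^m\in\fg_m$. These vectors $u+u'$ are dense in $U+U'$, so their $m$-th powers span $\Sym^m(U+U')$.
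\end{proof}

\begin{lemma}\label{lm:dense}
If $V$ is full for all $p$ in a dense subset of $\cY$, then every local Hamiltonian vector field annihilates $I$.
\end{lemma}

\begin{proof}
Let $h$ be a local holomorphic function, with Hamiltonian field $\vec X$, and write locally $I=P/Q$. If $V$ is full at $p$, successive approximation gives an element of $\cL_p$ with the same $(k+1)$-jet as $h$. The value of $Q\,\vec XP-P\,\vec XQ$ at a frame over $p$ depends only on this jet, so it is zero. Such frames are dense.
\end{proof}

\section{The four-holed sphere}\label{s:sphere}

In \S\ref{ss:coord} and \S\ref{ss:traces}, $\Sigma$ is a sphere with four punctures. A representation is a tuple with $M_1M_2M_3M_4=1$. We denote by $C_i$ the regular class of $M_i$.

\subsection{Coordinates}\label{ss:coord}
Let $\gamma$ and $\beta$ be the curves with monodromy $M_1M_2$ and $M_2M_3$. The image of $(\gamma,\beta)$ under any mapping class, possibly permuting the punctures, is called a \emph{standard pair}. Every curve is the first member of a standard pair. Any two curves are joined by a chain of standard pairs, because the Farey graph is connected. What we prove for $(\gamma,\beta)$ holds for every standard pair.

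When $\rho(\gamma)$ has distinct eigenvalues, we diagonalize it and write
$$D=M_1M_2=\diag(d_1,\dots,d_r),\qquad a=M_2,\qquad b=M_3,\qquad f_{ij}=a_{ij}b_{ji}.$$
Then $M_1=Da^{-1}$ and $M_4=(Db)^{-1}$. The twist by $t$ along $\gamma$ replaces $b$ by $tbt^{-1}$, and
\begin{equation}\label{eq:twisted}
\tr(a\,tbt^{-1})=\sum_{i,j}f_{ij}\,t_j/t_i .
\end{equation}

\begin{lemma}\label{lm:coord}
Let $c$ be non-Picard. A general $\rho\in\cX_c$ satisfies:
\begin{itemize}
\item[(i)] $\rho(\gamma)$ and $\rho(\beta)$ have distinct eigenvalues, and the ratios $d_j/d_i$, $i\neq j$, are distinct;
\item[(ii)] $f_{ij}\neq0$ for $i\neq j$;
\item[(iii)] if $r=2$, then $f_{12}f_{21}\neq1$.
\end{itemize}
Moreover, if $r\geq3$, let $U_2\subset C_2$ and $U_3\subset C_3$ be dense open sets stable under the normalizer of $\TT$. Then $a\in U_2$ and $b\in U_3$ for general $\rho\in\cX_c$.
\end{lemma}

\begin{proof}
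Property (i) follows from Lemma \ref{lm:general}(b).

Let $r\geq3$. By Lemma \ref{lm:products}, a general pair in $C_1\times C_2$ extends to a point of $\cX_c$, and so does a general pair in $C_3\times C_4$. Apply that lemma to the pairs $(M_1,M_2)$ and $(M_4^{-1},M_3^{-1})$, both of which have product $D$. Since $\cX_c$ is irreducible, this gives the last assertion. Property (ii) follows.

Let $r=2$. Put $D=\diag(d,d^{-1})$, $x=\tr D$ and $\tau_i=\tr M_i$. The equations $\tr a=\tau_2$ and $\tr Da^{-1}=\tau_1$ give
$$a_{11}=\frac{\tau_2d-\tau_1}{d-d^{-1}},\qquad a_{22}=\frac{\tau_1-\tau_2d^{-1}}{d-d^{-1}}.$$
We have $a_{12}a_{21}=a_{11}a_{22}-1$, and a similar computation applies to $b$. Thus
\begin{equation}\label{eq:rank2}
f_{12}f_{21}=\frac{q_{12}(x)\,q_{34}(x)}{(x^2-4)^2},\qquad q_{ij}(x)=x^2-\tau_i\tau_jx+\tau_i^2+\tau_j^2-4 .
\end{equation}
This function of $x$ is not zero. It is identically $1$ in two cases only. In the first, $q_{12}=q_{34}=x^2-4$, and all $\tau_i$ vanish. In the second, $\{q_{12},q_{34}\}=\{(x-2)^2,(x+2)^2\}$; then all $\tau_i$ are $\pm2$ and their product is $-16$. These are exactly the Picard points.
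\end{proof}

\subsection{Traces of curves}\label{ss:traces}
The \emph{simple traces} are the functions $\rho\mapsto\tr\rho(\alpha)^m$, where $\alpha$ is a curve and $m\in\Z$. Recall that loops around a puncture do not count as curves.

\begin{proposition}\label{pr:traces}
\begin{itemize}
\item[(a)] If $r=2$, every regular function on the affine character variety is integral over the ring generated by the simple traces.
\item[(b)] If $r\geq3$, then for every $c\in\cA$ the differentials of the simple traces span the cotangent space of $\cX$ at a general point of $\cX_c$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of {\rm(a)}]
We use the Fricke relations \cite{GoldmanFricke}. The ring of regular functions is generated by the $\tau_i$ and by $x=\tr M_1M_2$, $y=\tr M_2M_3$, $z=\tr M_1M_3$. They satisfy
$$x^2+y^2+z^2+xyz=\kappa_1x+\kappa_2y+\kappa_3z+\kappa_4,$$
where
$$\kappa_1=\tau_1\tau_2+\tau_3\tau_4,\qquad\kappa_2=\tau_2\tau_3+\tau_1\tau_4,\qquad\kappa_3=\tau_1\tau_3+\tau_2\tau_4,$$
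and $\kappa_4=4-\sum\tau_i^2-\tau_1\tau_2\tau_3\tau_4$. The function $\kappa_3-xy-z$ is the simple trace $\tr M_1M_2M_3M_2^{-1}$. By symmetry, $\kappa_1,\kappa_2,\kappa_3$ lie in the ring generated by the simple traces, and then so does $\kappa_4$. For an indeterminate $w$,
$$q_{12}(w)q_{34}(w)=w^4-\kappa_1w^3-(\kappa_4+4)w^2+(4\kappa_1-\kappa_2\kappa_3)w+\kappa_2^2+\kappa_3^2+4\kappa_4 .$$
The coefficients of the monic factors $q_{12}$ and $q_{34}$ are therefore integral over this ring. Hence so are the $\tau_i$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Let $N_\rho\subset\mathrm T_\rho\cX$ be the common kernel of the differentials. Take $\rho$ general in $\cX_c$ and $\xi\in N_\rho$. Represent $\xi$ by a first order deformation $(\dot D,\dot a,\dot b)$ with $\dot D$ diagonal. The traces of the powers of $D$ are stationary, so $\dot D=0$.

For $t=D^m$, $m\in\Z$, the matrices
$$a\,tbt^{-1},\qquad Da^{-1}\,tbt^{-1},\qquad(a\,tbt^{-1})^{-1}$$
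are monodromies of curves. They are obtained from $M_2M_3$, $M_1M_3$ and $(M_2M_3)^{-1}$ by Dehn twists along $\gamma$. Expand their traces as in \eqref{eq:twisted}. By Lemma \ref{lm:coord}(i) and the Vandermonde determinant, the quantities
$$a_{ij}b_{ji},\qquad(a^{-1})_{ij}b_{ji},\qquad(a^{-1})_{ij}(b^{-1})_{ji}\qquad(i\neq j)$$
are stationary. None of them vanishes at a general $\rho$. Let $R(a)$ be the collection of the ratios $a_{ij}/(a^{-1})_{ij}$, $i\neq j$. Taking quotients, we obtain
\begin{equation}\label{eq:stationary}
dR(\dot a)=0,\qquad dR(\dot b)=0 .
\end{equation}

Suppose first that $\xi$ is tangent to $\cX_c$. Then $\chi(a)$ and $\chi(b)$ are also stationary. Lemmas \ref{lm:coord} and \ref{lm:ratios}(a) give $\dot a=[u,a]$ and $\dot b=[v,b]$ with $u,v\in\ft$. As $f_{ij}$ is stationary and non-zero, $u_i-u_j=v_i-v_j$ for all $i,j$. So $u=v$, the deformation is a conjugation, and $\xi=0$.

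Thus the Hamiltonian fields of the simple traces span $\mathrm T_\rho\cX_c$ at a general point. They are combinations of the Hamiltonian fields of the functions $\ell_i$ attached to curves. By Proposition \ref{pr:flows}, with $k=0$ and $S$ a point, every $\Gamma$-invariant rational function on $\cX_c$ is constant.

Now $\rho\mapsto d\partial(N_\rho)$ is a rational map from $\cX_c$ to a Grassmannian of subspaces of $\mathrm T_c\cA$. It is $\Gamma$-invariant, since $\Gamma$ permutes the curves and preserves $\partial$. So it is constant, say equal to $N$. Let $(\dot c^{(1)},\dots,\dot c^{(4)})\in N$. For general $\rho$ this vector is the image of some $\xi\in N_\rho$. By \eqref{eq:stationary} and Lemma \ref{lm:coord}, a general $a\in C_2$ then admits a deformation with
$$dR(\dot a)=0,\qquad d\chi(\dot a)=\dot c^{(2)}.$$
Lemma \ref{lm:ratios}(b) gives $\dot c^{(2)}=0$. By symmetry among the punctures, $N=0$. So $N_\rho$ is tangent to $\cX_c$, and therefore zero.
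\end{proof}

\subsection{Powers of the roots}
We return to an arbitrary $\Sigma$, and to the function $I$ of Section \ref{s:twists}. The \emph{roots} of a curve at $p\in\cY$ are the covectors $d_p(\ell_i-\ell_j)$, $i\neq j$. They span the same space as the differentials of the traces of the powers of its monodromy.

\begin{proposition}\label{pr:roots}
Let $(\gamma,\beta)$ be a standard pair in some $\Sigma_\delta$. Let $p\in\cY$ be a point whose restriction to $\Sigma_\delta$ satisfies {\rm(i)--(iii)} of Lemma \ref{lm:coord}. Then each root of $\gamma$ at $p$ spans a full line.
\end{proposition}

\begin{proof}
By Corollary \ref{co:general}(a), Proposition \ref{pr:flows} applies to both $\gamma$ and $\beta$. Let $\ell$ be attached to $\gamma$, and let $u_1,\dots,u_{r-1}$ be the coordinates of $\ell-\ell(p)$ in an orthonormal basis of $\ft$. The functions $u_j$ and $\frac12\sum u_j^2$ belong to $\cL_p$. So the operators $\partial_j=\{u_j,\cdot\}$ and $\sum u_j\partial_j$ preserve $\cL_p$. The $\partial_j$ commute and annihilate all the $u_i$. Hence for $h\in\cL_p$, $m\geq1$ and any multi-index $\nu$,
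\begin{equation}\label{eq:powers}
\Big(\sum_ju_j\partial_j\Big)^m\partial^\nu h=\sum_{|\alpha|=m}\frac{m!}{\alpha!}\,u^\alpha\,\partial^{\alpha+\nu}h\ \in\ \cL_p\cap\fm^m .
\end{equation}

Let $L$ be a linear form on $\Sym^mV$ that vanishes on $\fg_m$. It defines a homogeneous polynomial $P(\mu)=L\big((d_p\,\mu(\ell))^m\big)$ on $\ft^*$. We must show that $P$ vanishes at the linear forms $\theta_i-\theta_j$. Permuting the eigenvalues, it suffices to treat $\theta_2-\theta_1$.

Regard $P$ as a differential operator $P(\partial)$ with constant coefficients on $\ft$. Applying $L$ to the leading term of \eqref{eq:powers} gives $(\partial^\nu P(\partial)h)(p)=0$ for all $\nu$. By (T1), this means that $P(\partial)$ annihilates the germ $\theta\mapsto h(e^\theta\cdot p)$.

We may take for $h$ the logarithm of any eigenvalue of $\rho(\beta)$. By analytic continuation on $\ft$, the operator $P(\partial)$ annihilates the logarithm of every eigenvalue of $a\,tbt^{-1}$, $t=e^\theta$. Here $a$ and $b$ are the matrices at $p$.

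Put $x_i=t_{i+1}/t_i$. The matrix $b(x)=(t_r/t_1)\,tbt^{-1}$ has entries
$$b(x)_{ij}=b_{ij}\,(x_1\cdots x_{i-1})(x_j\cdots x_{r-1}).$$
The only non-zero entry of $b(0)$ is $b_{1r}$. So $a\,b(0)$ has rank one and trace $f_{r1}\neq0$. Hence $a\,b(x)$ has a simple eigenvalue $\eta(x)$, holomorphic near $x=0$, with $\eta(0)=f_{r1}$. Write $\log\eta=\sum_\alpha c_\alpha x^\alpha$. The operator $P(\partial)$ annihilates
$$\theta_1-\theta_r+\sum_\alpha c_\alpha e^{\mu_\alpha(\theta)},\qquad\mu_\alpha(\theta)=\sum_i\alpha_i(\theta_{i+1}-\theta_i).$$
It follows that $c_\alpha P(\mu_\alpha)=0$ for all $\alpha\neq0$. Since $P$ is homogeneous, it is enough to show that $\eta(x_1,0,\dots,0)$ is not constant.

If $r\geq3$, only the last column of $b(x_1,0,\dots,0)$ is non-zero. Then $\eta(x_1,0,\dots,0)=f_{r1}+f_{r2}x_1$, and $f_{r2}\neq0$. If $r=2$, then
$$\eta+x_1^2/\eta=f_{21}+(f_{11}+f_{22})x_1+f_{12}x_1^2 .$$
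A constant $\eta$ would give $f_{12}f_{21}=1$, which is excluded by (iii).
\end{proof}

\section{Malgrange-Galois groupoid of isomonodromy equations}\label{s:main}

\subsection{Invariants of the mapping class group}

\begin{proposition}\label{pr:betti}
Assume that $S$ is not a Picard point. Let $I$ be a differential function on $\cY$ that is invariant under a subgroup of finite index of $\Gamma$. Then every local Hamiltonian vector field annihilates $I$.
\end{proposition}

\begin{proof}
Consider the following conditions on a point $p\in\cY$, with underlying representation $\rho$.
\begin{enumerate}
\item The map $S\to\cA$ is an immersion at the image of $p$, and $\rho$ is general in the sense of Lemma \ref{lm:general}(b).
\item Properties (i)--(iii) of Lemma \ref{lm:coord} hold for all standard pairs in all $\Sigma_\delta$.
\item For each $\delta\in\cP$, the roots of the curves of $\Sigma_\delta$ span the pullback to $V$ of the cotangent space of $\cX(\Sigma_\delta)$.
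\item For each standard pair $(\gamma,\beta)$ and each root $v$ of $\gamma$, we have $B(v,d_p\tr\rho(\beta))\neq0$.
\end{enumerate}
They hold outside a countable union of proper analytic subsets. For (2), use Corollary \ref{co:general}(b). For (3) with $r\geq3$, use this corollary and Proposition \ref{pr:traces}(b). For (3) with $r=2$, use Proposition \ref{pr:traces}(a): if a function on $\cY$ is algebraic over the field generated by some other functions, then at a general point its differential is a combination of theirs. For (4), note that by \eqref{eq:twisted} and (ii) the bracket in question is a non-zero Laurent polynomial along a general orbit of the twist.

By Lemma \ref{lm:dense}, it suffices to prove that $V$ is full at such a point $p$. Let $\cR\subset V$ be the set of roots of all curves of all $\Sigma_\delta$. By Proposition \ref{pr:roots}, each of them spans a full line.

\emph{The set $\cR$ spans $V$.} Let $\xi\in\mathrm T_p\cY$ be annihilated by $\cR$, and let $\bar\xi$ be its image in $H^1(\Sigma,\ad\rho)$. By (3), $\bar\xi$ restricts to zero on each $\Sigma_\delta$, hence on each pair of pants. The group $H^0$ vanishes on each pair of pants, by irreducibility. So the Mayer--Vietoris sequence identifies $\bar\xi$ with an element $(\xi_\delta)$ of $\bigoplus_{\delta\in\cP}H^0(\delta,\ad\rho)$. The same sequence for $\Sigma_\delta$ identifies the restriction of $\bar\xi$ with $\xi_\delta$. Hence $\bar\xi=0$, and then $\xi=0$ by (1).

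\emph{The set $\cR$ is connected}, when we join $v$ and $v'$ whenever $B(v,v')\neq0$. By (4), each root of $\gamma$ is joined to a root of $\beta$, so no vertex is isolated. This has the following consequence:
\begin{itemize}
\item[($*$)] if $v\in\cR$ is a linear combination of $v_1,\dots,v_m\in\cR$, then $v$ lies in the same component as some $v_i$.
\end{itemize}
Indeed, a neighbor of $v$ is a neighbor of some $v_i$.

Opposite roots lie in the same component. Among $d(\ell_i-\ell_j)$, $d(\ell_j-\ell_k)$ and $d(\ell_i-\ell_k)$, each is a combination of the other two. By ($*$) all three lie in one component. So all the roots of a given curve lie in one component. By (4) and the connectedness of the Farey graph, the same is true for all the roots of all curves of a given $\Sigma_\delta$. Finally, let $\delta'\in\cP$ be a boundary curve of $\Sigma_\delta$. By (3), its roots are combinations of roots of curves of $\Sigma_\delta$. By ($*$), $\Sigma_\delta$ and $\Sigma_{\delta'}$ give the same component. Since $\Sigma$ is connected, so is $\cR$.

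We can now choose $v_1,\dots,v_m\in\cR$ that span $V$, such that each $v_i$ with $i>1$ is joined to an earlier one. By Lemma \ref{lm:sum} and induction, $V$ is full.
\end{proof}

\subsection{Computation of the groupoid}

\begin{theorem}\label{th:main}
Unless $S$ is a Picard point, the Malgrange-Galois groupoid of the isomonodromy foliation is
$$
\Mal(\cF)=\Big\{\phi\colon(M_t,m)\to(M_{t'},m')\ \Big|\ s\circ\phi=s;\ \ \phi^*\omega=\omega\Big\}.
$$
\end{theorem}

\begin{proof}
Let $I$ be a differential invariant of order $k$. By (F2) it defines a meromorphic function on $\widetilde T\times\mathrm R_k\cY$ that does not depend on the first factor. This is a $\Gamma_T$-invariant differential function on $\cY$. By Proposition \ref{pr:betti} and (F3), $I$ is annihilated by all local Hamiltonian vector fields on the fibers $M_t$.

By the Darboux theorem with parameters, $M_t$ has local coordinates $(z,s)$ in which $\omega$ is the standard form in $z$. So an orbit of $\cG$ in $\mathrm R_k(M/T)$ is a bundle over a fiber of $M\to S$, and this base is connected. The fiber of the bundle is the group of $k$-jets of maps $(z,s)\mapsto(\phi(z,s),s)$ that fix the origin and are symplectic in $z$. This group is an extension of a symplectic group by a unipotent group, hence connected. The orbits are therefore connected.

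By the Poincar\'e lemma, the tangent spaces of the orbits are spanned by $\cF^{(k)}$ and the prolongations of the local Hamiltonian fields. So $I$ is constant on the orbits of $\cG$, and $\Mal(\cF)=\cG$.
\end{proof}

\subsection{Consequences}
We first restate the theorem in the form used in \cite{BCD}. Suppose that $T$ is an open subset of $\C^d$, and let $\vec X_1,\dots,\vec X_d$ be the lifts of the $\partial/\partial t_i$ tangent to $\cF$. Define $\Mal(\vec X_1,\dots,\vec X_d)$ as the groupoid of symmetries of the common rational first integrals of their prolongations to the frame bundles $\mathrm R_kM$.

\begin{corollary}\label{co:fields}
Unless $S$ is a Picard point,
\begin{multline*}
\Mal(\vec X_1,\dots,\vec X_d)=\Big\{\phi\ \Big|\ s\circ\phi=s;\ \ \phi^*dt_i=dt_i;\ \ \phi_*\vec X_i=\vec X_i;\\
\phi^*\omega\equiv\omega\mod dt,\,ds\Big\}.
\end{multline*}
\end{corollary}

\begin{proof}
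The listed objects are preserved by the commuting fields $\vec X_i$, which gives the inclusion $\subset$. For the converse, extend a frame $\psi$ of a fiber $M_t$ to the frame
$$\widehat\psi(\varepsilon,\varepsilon')=\exp\Big(\sum\varepsilon_i\vec X_i\Big)\big(\psi(\varepsilon')\big)$$
of $M$. Every $k$-frame of $M$ has the form $\widehat\psi\circ\lambda$, where $\lambda$ is the $k$-jet of a change of coordinates. Let $I$ be a common first integral. For general $\lambda$, the function $\psi\mapsto I(\widehat\psi\circ\lambda)$ is a differential invariant of $\cF$. If $\phi$ lies in the right hand side, then its restriction to a fiber lies in $\cG$, and $\phi\circ\widehat\psi=\widehat{\phi\circ\psi}$. By Theorem \ref{th:main}, $\phi$ preserves $I$.
\end{proof}

\begin{example}
For $g=0$, the dense open subset of $M$ where the bundle is trivial is birational to the phase space of \eqref{eq:schl}. So Corollary \ref{co:fields} gives the groupoid of the Schlesinger system for any fixed exponents and for any irreducible algebraic family of exponents. There is no exception if $r\geq3$ or $n\geq5$.

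For $(g,n,r)=(0,4,2)$ and $T=\C\setminus\{0,1\}$, the space $M$ is Okamoto's phase space of Painlev\'e VI \cite{IIS}. Up to order, the parameters of \cite{BCD} are $\theta_1,\theta_2,\theta_3,\theta_4-1$. Thus the formula of \cite{BCD} remains valid on every irreducible subvariety of $\C^4$ of positive dimension.
\end{example}

A \emph{solution depending analytically on $s$} is a germ of holomorphic section $\sigma$ of $M\to T\times S$ such that each $\sigma(\cdot,s)$ is tangent to $\cF$.

\begin{corollary}\label{co:pde}
Let $\dim S>0$ and let $\sigma(t,s)$ be a solution depending analytically on $s\in S$. If the graph of $\sigma$ is Zariski dense in $M$, then every algebraic partial differential equation in $(t,s)$ satisfied by $\sigma$ is a consequence of the isomonodromy equations.
\end{corollary}

\begin{proof}
Let $J_k$ be the variety of $k$-jets of all solutions depending analytically on $s$. It is defined by the isomonodromy equations and their derivatives. Let $W\subset J_k$ be the Zariski closure of the jets of $\sigma$. We must show that $W=J_k$.

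The fiber of $J_k\to M$ at $m\in M_t$ is the space of $k$-jets of sections of $M_t\to S$ through $m$. The foliation $\cF$ prolongs to $J_k$, and $W$ is invariant under the prolongation. By hypothesis, $W$ dominates $M$.

For a frame $\varphi$ of $M_t$ at $m$, the set $\varphi^{-1}(W_m)$ is a subvariety of a fixed quasi-projective variety, namely that of $k$-jets at the origin of submanifolds of dimension $\dim S$. The ratios of the Chow coordinates of its closure are rational functions of $\varphi$. They are constant along $\cF^{(k)}$. By Theorem \ref{th:main}, for general $m$ the set $W_m$ is stable under the isotropy group of $\cG$ at $m$. In Darboux coordinates centered at $m$, this group contains the maps $(z,s)\mapsto(z+h(s),s)$ with $h(0)=0$. These act transitively on the fiber of $J_k$. Hence $W=J_k$.
\end{proof}

The density hypothesis cannot be removed, since an algebraic relation on the graph is itself an additional equation. For Painlev\'e VI it fails only when $\sigma(\cdot,s)$ satisfies an algebraic differential equation of order at most one, that is, for the algebraic and Riccati solutions \cite{Watanabe}. So Corollary \ref{co:pde} extends the hypertranscendence statement of \cite{BCD} to all other solutions, on every subvariety of the parameter space.

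\appendix

\section{Products of two regular classes}\label{a:products}

\begin{lemma}\label{lm:products}
Let $C_1,C_2\subset G$ be regular conjugacy classes. The product map $C_1\times C_2\to G$ is dominant, and a general pair is irreducible. If $r\geq3$ and $U\subset C_2$ is open and dense, then a general pair is conjugate to $(Da^{-1},a)$ with $D\in\TT$ and $a\in U$.
\end{lemma}

\begin{proof}
For $r=2$, the traces of $M_1$, $M_2$ and $M_1M_2$ can be prescribed arbitrarily. Given the first two, the pair is irreducible for all but at most two values of the third \cite{GoldmanFricke}. The members of an irreducible pair are not scalar, hence regular. This proves the lemma for $r=2$.

Let $r\geq3$. Let $\Omega\subset\overline{C_2}$ be the open set where all principal minors of $a$, or equivalently of $a^{-1}$, are non-zero. Put
$$P=\{(D,a)\in\TT\times\Omega:\ Da^{-1}\in\overline{C_1}\}.$$
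It is defined by $r-1$ equations, so each component has dimension at least $r^2-r$.

The fibers of $P\to\Omega$ are finite, by an argument of Friedland \cite{Friedland}. Indeed
$$\chi_k(Da^{-1})=\sum_{|J|=k}\Big(\prod_{j\in J}d_j\Big)\det(a^{-1})_{J,J}$$
is homogeneous in $d\in\C^r$. These $r$ polynomials have no common zero $d\neq0$, as one sees by taking for $k$ the size of the support of $d$. So they define a finite map. Consequently each component of $P$ has dimension $r^2-r$ and dominates $C_2$.

Next we find a point of $P$ with $D$ not scalar. Let $\alpha'_i$ and $\alpha_i$ be the eigenvalues of $C_1$ and $C_2$. Since $r\geq3$, we can order them so that $\tau=\alpha_1+\alpha_2\neq0$. Put $e=\alpha_1\alpha_2\alpha_1'\alpha_2'$ and
$$a=a_0\oplus\diag(\alpha_3,\dots,\alpha_r),\qquad D=\diag(d,e/d,\alpha_3\alpha_3',\dots,\alpha_r\alpha_r'),$$
where $a_0$ is a $2\times2$ matrix with diagonal $(x,\tau-x)$ and determinant $\alpha_1\alpha_2$. We have $Da^{-1}\in\overline{C_1}$ as soon as
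$$d(\tau-x)+xe/d=\alpha_1\alpha_2(\alpha_1'+\alpha_2').$$
For general $d$ this equation has a solution $x$, and $x\neq0,\tau$ because $\tau\neq0$. This gives the required point. Let $P_0$ be a component of $P$ through it.

Let $(D,a)$ be general in $P_0$. Then $D$ is not scalar and $a$ is general in $C_2$. A regular matrix has finitely many invariant subspaces. So every proper non-zero $a$-invariant subspace has all its Pl\"ucker coordinates different from zero, and cannot be invariant under $D$. The pair $(Da^{-1},a)$ is therefore irreducible.

Let $O\subset\overline{C_1}$ be the conjugacy class of $Da^{-1}$ at a general point of $P_0$. The product map $O\times C_2\to G$ is a submersion at irreducible pairs, because the annihilator of the image of its differential is their common centralizer in $\mathfrak{sl}_r$. So a general fiber of $P_0\to\TT$ has dimension at most
$$\dim O+\dim C_2-\dim G\leq(r-1)^2 .$$
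But $\dim P_0=(r-1)^2+\dim\TT$. It follows that $O=C_1$ and that $P_0$ dominates $\TT$.

Finally, consider the rational map $G\times P_0\to C_1\times C_2$ that conjugates the pair $(Da^{-1},a)$ by an element of $G$. A general $D$ has distinct eigenvalues, so the general fibers have dimension $r-1$. The image has dimension $2(r^2-r)$, so the map is dominant. All the assertions follow.
\end{proof}

\section{A matrix and its adjugate}\label{a:adjugate}

In this appendix $r\geq3$. For an $r\times r$ matrix $a$ whose adjugate has no zero entry, put
$$R(a)=\big(a_{ij}/\adj(a)_{ij}\big)_{i\neq j}.$$
On $G$ this is the map used in \eqref{eq:stationary}. It is homogeneous and invariant under conjugation by $\TT$. So the kernel of the differential of $(R,\chi_{r-1},\chi_r)$ at $a$ contains $[\ft,a]$, which has dimension $r-1$. We call $a$ \emph{rigid} if the kernel equals $[\ft,a]$. Rigid matrices form a Zariski open cone, stable under the normalizer of $\TT$.

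\begin{lemma}\label{lm:nilpotent}
There is a rigid regular nilpotent matrix.
\end{lemma}

\begin{proof}
Define $N$ by $Ne_1=0$ and $Ne_j=e_{j-1}$ for $j\geq2$. Then $\adj N=\pm e_1\otimes e_r^*$. We shall write $N$ in a suitable basis.

\emph{Choice of the basis.} Consider the symmetric bilinear forms $\eta$ with $\eta(e_1,\cdot)=e_r^*$. To each of them attach the skew form
$$\sigma(x,y)=\eta(x,Ny)-\eta(Nx,y).$$
The vector $e_1$ lies in the kernel of $\sigma$, and $\sigma_{jk}=\eta_{j,k-1}-\eta_{j-1,k}$ for $2\leq j<k\leq r$. Given arbitrary $\sigma_{jk}$, these equations can be solved for $\eta$ by induction on $j$. So a general $\eta$ induces a general skew form on $\C^r/\C e_1$. The kernel of such a form is zero or a general line. Hence
\begin{equation}\label{eq:kernel}
\ker\sigma\cap\ker e_r^*=\C e_1 .
\end{equation}
A general $\eta$ is also non-degenerate, as the antidiagonal form shows. Fix such an $\eta$. Choose an $\eta$-orthogonal basis in which all coordinates of $e_1$ are non-zero, and scale it so that $e_1$ becomes $u=(1,\dots,1)^{\mathrm T}$. In this basis $\adj N=uv$ for a row vector $v$, and $\eta=\pm\diag(v_1,\dots,v_r)$. In particular no $v_j$ is zero.

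\emph{Rigidity.} Let $\dot a$ be in the kernel of the differential of $(R,\chi_{r-1},\chi_r)$ at $N$. It is tangent to the hypersurface $\det a=0$, which is smooth at $N$. On this hypersurface $\adj a=uv$, with $au=0$ and $va=0$. After modifying $\dot a$ by an element of $[\ft,N]$, we may keep $u$ equal to $(1,\dots,1)^{\mathrm T}$. Writing $m_{ij}=R(a)_{ij}$, we then have
$$a_{ij}=m_{ij}v_j\quad(i\neq j),\qquad a_{jj}=-\sum_{i\neq j}m_{ji}v_i=-\sum_{i\neq j}m_{ij}v_i,\qquad\chi_{r-1}(a)=\sum_jv_j .$$
The two expressions for $a_{jj}$ come from $au=0$ and $va=0$. The $m_{ij}$ and $\chi_{r-1}$ are stationary, so
$$\sum_{i\neq j}(m_{ij}-m_{ji})\dot v_i=0\quad\text{for all }j,\qquad\sum_j\dot v_j=0 .$$
In our basis, the matrix of $\sigma$ has entries $\pm v_iv_j(m_{ij}-m_{ji})$. So the vector $x$ with $x_i=\dot v_i/v_i$ lies in $\ker\sigma$ and satisfies $\eta(u,x)=0$. By \eqref{eq:kernel}, $\dot v=zv$ for some $z\in\C$. As $a$ is linear in $v$ for fixed $m_{ij}$, we get $\dot a=zN$.

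The variation of $\adj a$ is then $(r-1)z\adj N$, by homogeneity. It is also $u\dot v=z\adj N$. Since $r\geq3$, we conclude that $z=0$.
\end{proof}

\begin{lemma}\label{lm:ratios}
Let $C\subset G$ be a regular conjugacy class.
\begin{itemize}
\item[(a)] A general $a\in C$ is rigid.
\item[(b)] Let $\dot c\in\C^r$ with $\dot c_r=0$. Suppose that for general $a\in C$ there is a matrix $\dot a$ with $dR(\dot a)=0$ and $d\chi(\dot a)=\dot c$. Then $\dot c=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N$ be given by Lemma \ref{lm:nilpotent}. Since $\chi$ is a submersion at $N$, there are regular matrices $a_\varepsilon$, tending to $N$ as $\varepsilon\to0$, with $\chi_j(a_\varepsilon)=\varepsilon^j\chi_j(C)$ for all $j$. For small $\varepsilon\neq0$ the matrix $a_\varepsilon/\varepsilon$ lies in $C$ and is rigid. This proves (a).

For (b), perturb $a_\varepsilon$ so that $a_\varepsilon/\varepsilon$ is general in $C$, and let $\dot a_\varepsilon$ be the corresponding deformation. Suppose that $\dot c\neq0$, and that the least index $k$ with $\dot c_k\neq0$ satisfies $k\leq r-2$. Regard $\xi_\varepsilon=\varepsilon^{1-k}\dot a_\varepsilon$ as a tangent vector at $a_\varepsilon$. By homogeneity,
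$$dR(\xi_\varepsilon)=0,\qquad d\chi_j(\xi_\varepsilon)=\varepsilon^{j-k}\dot c_j .$$
So the image of $\xi_\varepsilon$ under the differential of $(R,\chi_{r-1},\chi_r)$ tends to $0$. Near $N$ this differential has constant rank and kernel $[\ft,a]$. Hence $\xi_\varepsilon\to0$ modulo $[\ft,a_\varepsilon]$, and $\dot c_k=d\chi_k(\xi_\varepsilon)\to0$. This is a contradiction, so $\dot c_1=\dots=\dot c_{r-2}=0$.

On $G$ we have $R(a^{-1})_{ij}=1/R(a)_{ij}$ and $\chi_j(a^{-1})=\chi_{r-j}(a)$. The same argument applied to $C^{-1}$ gives $\dot c_{r-1}=\dots=\dot c_2=0$. Since $r\geq3$, the two conclusions together give $\dot c=0$.
\end{proof}

\end{document}
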